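# Moduli spaces of rank two sheaves on projective space are connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonempty Gieseker–Maruyama moduli space of semistable rank two sheaves on $\mathbb P^n_{\mathbb C}$, $n\ge3$, is connected, and in fact rationally chain connected. This was open already for $\mathbb P^3$. We also determine, for every $n$, which of these moduli spaces are nonempty.

## 1. Introduction

Let $M(P)$ be the moduli space of Gieseker semistable sheaves on $\mathbb P^n_{\mathbb C}$ with Hilbert polynomial $P$. In rank one, $M(P)$ is connected by Hartshorne's theorem on Hilbert schemes [H1]. Pardue [Pa] extended that theorem to Quot schemes of split bundles. This does not settle the question for $M(P)$, because the connecting curves can leave the semistable locus.

The rank two problem on $\mathbb P^3$ is recorded as open by Almeida, Jardim and Tikhomirov [AJT], and again in the recent paper [ABJR]. Normalize $c_1\in\{0,-1\}$. The main cases in which connectedness was known are:

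- maximal $c_3$, by Okonek–Spindler [OS] and Schmidt [Sch];
- several spaces with $c_2=2$, by Jardim–Markushevich–Tikhomirov [JMT] and [AJT];
- $c_1=c_2=0$ and $-20\le c_3\le-4$, by Guimarães–Jardim [GJ];
- $c_1=-1$ and $c_3=c_2^2-2$, by Almeida–Jardim–Oliveira [AJO];
- $(c_1,c_2)=(-1,1)$, by Almeida–Bignami–Jardim–Ricolfi [ABJR].

On other threefolds, rank two moduli spaces can be disconnected [TV]. We settle the problem for all Chern classes and in all dimensions.

**Theorem A.** *Let $n\ge3$ and let $P$ be the Hilbert polynomial of a rank two sheaf on $\mathbb P^n_{\mathbb C}$. Any two points of $M(P)$ are joined by a chain of rational curves. In particular, $M(P)$ is connected if it is nonempty.*

The proof also gives a rank two version of Macaulay's classification of Hilbert polynomials. Put
$$q(t)=2\binom{t+n}{n}-P(t).$$

**Theorem B.** *Let $n\ge 3$. There is a semistable rank two sheaf on $\mathbb P^n$ with $c_1\in\{0,-1\}$ and Hilbert polynomial $P$ if and only if $q=0$ or one of the following holds.*

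1. *$q(t)=2\binom{t+k}{k}-\binom{t+k-1}{k}+\chi(\mathcal O_Z(t-1))$, where $1\le k\le n-1$ and $Z\subsetneq\mathbb P^k$.*
2. *$q(t)=2\binom{t+k}{k}+\chi(\mathcal O_Z(t-1))$, where $0\le k\le n-2$ and $Z\subsetneq\mathbb P^{k+1}$.*

*Here $Z$ is a closed subscheme, possibly empty.*

For $n=3$, Theorem B recovers the list in [AJO, Main Theorem (a)]. Ranks greater than two and positive characteristic are not treated here.

**Method.** We adapt the strategy of Baldwin's construction of moduli of stable maps [Ba]. She uses semistable replacement and separatedness to avoid testing the semistability of limits. Following Kim and Pandharipande [KP], she proves connectedness by degenerating a general translate under a one-parameter subgroup and then joining the special limits in one family.

For sheaves, the naive limit can be unstable, and we cannot describe its semistable replacement. We therefore take limits in $M(P)$ itself and choose a point of highest weight. Near such a point, general translates of deformations need no semistable replacement (Lemma 4.1). Applied to Hartshorne's distraction [H1], this forces the sheaf into one of a few standard families, which we then connect. The procedure of distracting, translating and degenerating comes from [H1, Pa]. The new step is to make it compatible with stability.

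## 2. Extremal points

Throughout, $n\ge3$, $M=M(P)$ and $c_1\in\{0,-1\}$. We write $P_E$ for the Hilbert polynomial of $E$ and compare polynomials at large arguments.

We use the following facts from [HL]. The scheme $M$ is projective, and its points are the S-equivalence classes of semistable sheaves. Stability and semistability are open in flat families. Stable sheaves are simple, and semistable sheaves are slope semistable.

The group $GL_{n+1}$ acts on $\mathbb C[x_0,\dots,x_n]$ by substitution, and hence on $M$. The GIT construction of $M$ is equivariant, so $M$ embeds equivariantly in the space of lines of a representation of $GL_{n+1}$.

Two points of a projective scheme are *equivalent* if a chain of rational curves joins them. Hartshorne's theorem, in the form we use, says that any two points of a Hilbert scheme of projective space are equivalent [H1, Pa].

A morphism from an open subset of affine space to a projective scheme has its image in one equivalence class: restrict to lines and use properness. In particular:

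> **(F)** In a flat family over an open subset of affine space, all semistable members give equivalent points of $M$.

Likewise, each equivalence class is $GL_{n+1}$-invariant and closed under limits along one-parameter subgroups.

**Lemma 2.1.** *Let $E\subset\mathcal O^2$ have torsion quotient $Q$ and $c_1(E)\in\{0,-1\}$. For $0\ne v\in\mathbb C^2$, let $Q_v\subset Q$ be the subsheaf generated by $v$. Then $E$ is stable if and only if $2P_{Q_v}>P_Q$ for all $v$. It is semistable if and only if $2P_{Q_v}\ge P_Q$ for all $v$.*

*Proof.* The saturated rank one subsheaves of $E$ are its intersections with saturated subsheaves $\mathcal O(-a)\subset\mathcal O^2$. Those with $a\ge1$ have slope less than that of $E$. The others are the sheaves $E\cap\mathcal Ov$, whose Hilbert polynomials are $P_{\mathcal O}-P_{Q_v}$. ∎

Let $\lambda_j(s)$ multiply $x_j$ by $s$ and fix the other variables. Let $B$ be the Borel subgroup preserving $\langle x_0\rangle\subset\langle x_0,x_1\rangle\subset\cdots$. The $B$-invariant closed subvarieties of $\mathbb P^n$ are the linear spaces
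$$\Pi_j=\{x_0=\dots=x_{j-1}=0\}.$$

Fix an equivalence class $\mathcal C\subset M$. Its linear span is a representation $W$ of $GL_{n+1}$. Let $\chi=(\chi_0,\dots,\chi_n)$ be the lexicographically largest weight of $W$. We call the points of $\mathcal C\cap\mathbb P(W_\chi)$ *extremal*.

**Lemma 2.2.**

1. *Every class contains an extremal point, and extremal points are fixed by $B$.*
2. *Let $z$ be extremal. If $y\in M$ is fixed by $\lambda_0,\dots,\lambda_{j-1}$ and $\lim_{s\to0}\lambda_j(s)y=z$, then $y=z$.*

*Proof.* Take a point of $\mathcal C$ with nonzero $\chi$-component. Taking limits as $s\to\infty$ successively under $\lambda_0,\dots,\lambda_n$ gives an extremal point. The root operators $x_i\,\partial/\partial x_l$ with $i<l$ raise weights lexicographically, so they kill $W_\chi$. This proves (1).

In (2) we have $y\in\mathcal C$. All weights occurring in $y$ begin with $(\chi_0,\dots,\chi_{j-1})$, and $\chi_j$ is the smallest $\lambda_j$-weight occurring in $y$. By maximality of $\chi$, it is also the largest. So $\lambda_j$ fixes $y$. ∎

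Suppose that $E$ is stable and $[E]$ is $B$-fixed. The pairs $(b,\ bE\xrightarrow{\sim}E)$ form a linear algebraic group $G$, which is an extension of $B$ by the scalars. Thus $G$ is connected and solvable, and each $\lambda_j$ lifts to $G$. It acts on $E$ and on $R=E^{\vee\vee}$. In particular, the associated subvarieties of $R/E$ are among the $\Pi_j$ with $j\ge2$.

## 3. The reflexive hull

For $\gamma\ge1$ define $R_\gamma$ by
$$0\to\mathcal O(-2)\xrightarrow{(x_0,\,x_1,\,x_2^\gamma)}\mathcal O(-1)^2\oplus\mathcal O(\gamma-2)\to R_\gamma\to0 .$$
There are many torus-invariant stable reflexive sheaves of rank two [GK]. Invariance under $B$ is much more restrictive.

**Lemma 3.1.** *If $E$ is stable and $[E]$ is $B$-fixed, then $R=E^{\vee\vee}$ is $\mathcal O^2$, $R_1$ or $R_2$.*

*Proof.* If $R$ splits, slope semistability gives $R=\mathcal O^2$. Assume it does not split. We use the Serre construction, as in [H2]. Take the least $a$ with $H^0(R(a))\ne0$, and a $G$-eigenvector in this space. It gives
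$$0\to\mathcal O(-a)\to R\to I_Y(a+c_1)\to0,$$
where $Y$ is nonempty, $B$-invariant and of codimension at least two. At points of codimension at least three, $R$ has depth at least two, so $I_Y$ does too. Hence all associated points of $Y$ have codimension two.

Recall that a $B$-invariant homogeneous ideal is monomial, and is closed under replacing a factor $x_l$ of a monomial by $x_i$ for $i<l$. The ideal of $Y$ is $(x_0,x_1)$-primary. So its minimal generators are $x_0^ix_1^{a_i}$, $0\le i\le s$, with $a_0>\dots>a_s=0$. At the generic point of $Y$ the sheaf $R$ is free, so $I_Y$ has two generators there. Thus $s=1$, and $Y$ has ideal $(x_0,x_1^\delta)$.

Line bundles on $\mathbb P^n$ have no $H^1$, so the Koszul resolution of $I_Y$ lifts. This presents $R$ as the cokernel of a map from a line bundle to a sum of three line bundles, with entries $x_0,x_1^\delta,f$. Since $R$ is free at the generic point of $Y$, we have $f\notin(x_0,x_1)$. Since $R$ does not split, $f$ is not constant.

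So $(x_0,x_1^\delta,f)$ is a complete intersection of height three, and it is saturated because $n\ge3$. It defines a Fitting subscheme of $R$, so it is $B$-invariant. It is therefore generated by powers of $x_0,x_1,x_2$, and the replacement property forces it to be $(x_0,x_1,x_2^\gamma)$.

Hence $R$ is a twist of $R_\gamma$. Now $c_1(R_\gamma)=\gamma-2$ and $\mathcal O(\gamma-2)\subset R_\gamma$. Slope semistability gives $\gamma\le2$, and the normalization of $c_1$ makes the twist trivial. ∎

The sheaf $R_1$ is slope stable, hence simple. For $R_2$ we have $h^0(R_2)=1$ and
$$0\to\mathcal O\to R_2\to I_{\Pi_2}\to0.\tag{1}$$
After subtracting a scalar, an endomorphism of $R_2$ factors through a map $I_{\Pi_2}\to R_2$. By reflexivity this map extends to $\mathcal O$. So $\operatorname{End}(R_2)$ is spanned by the identity and one endomorphism of square zero.

## 4. Extremal sheaves are simple along a hyperplane

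In this section $E$ is stable, $[E]$ is extremal, and $R=E^{\vee\vee}$.

### 4.1. Set-up

We treat two situations together.

- **(I)** $R=\mathcal O^2$, $0\le j\le n-2$, and $Q=R/E$ is a torsion $\mathcal O_{\Pi_j}$-module.
- **(II)** $R=R_\gamma$ with $\gamma\in\{1,2\}$, and $j=0$.

Put $d=n-j$, $y_i=x_{j+i}$ and $\lambda=\lambda_j$. Let $A=\mathbb C[y_0,\dots,y_d]$ and $A'=\mathbb C[y_1,\dots,y_d]$. For an integer $w\ge0$ specified below, set
$$F=Ae\oplus Ae',\qquad F'=A'e\oplus A'e',\qquad \deg e=0,\quad\deg e'=-w .$$
Let $\lambda$ act on $F$ by scaling $y_0$ and fixing $F'$. We realize the graded module of $R|_{\Pi_j}$ as a $\lambda$-invariant submodule $N\subset F$.

In (I), lift $\lambda$ to $G$. After multiplying the lift by a scalar character, there is a basis $e,e_+$ of $H^0(R)$ with weights $0,w$, where $w\ge0$. Identify $e_+$ with $y_0^we'$, and put $N=Ae\oplus Ae_+$.

In (II), put $w=\gamma-1$ and
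$$N=y_0F+A\,(y_1e+y_2^\gamma e').$$
The three generators satisfy the relation defining $R_\gamma$, so this is the module of $R_\gamma$. In particular, $R_1\subset\mathcal O^2$.

For $w>0$ and $c\in\mathbb C$, let $u_c$ be the $A$-linear automorphism
$$e\mapsto e+cy_0^we',\qquad e'\mapsto e'.$$
For $w=0$ put $u_c=1$. These maps preserve $N$, and $\lambda(s)u_c\lambda(s)^{-1}=u_{s^wc}$.

In (II), Section 3 shows that every automorphism of $R$ is a scalar multiple of some $u_c$. By conjugacy of maximal tori in $\operatorname{Aut}(R)\rtimes\mathbb G_m$, we can choose the identification of $R$ with $\widetilde N$ so that $E$ is $\lambda$-invariant.

In both situations let $K\subset N$ be the saturated submodule defining $E/I_{\Pi_j}R$. It is $\lambda$-invariant, so
$$K=\bigoplus_{i\ge0}y_0^iK_i,\qquad K_0\subset K_1\subset\dots\subset F'.$$

Let $o=(0,\dots,0,1)$. The only possible associated prime of $F/N$ is $(y_0)$. The associated subvarieties of $N/K$ are $B$-invariant, so they contain $o$. Hence:

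> **(N1)** A form that does not vanish at $o$ is a nonzerodivisor on $F/K$.

The determinant of two homogeneous elements of $K_i$ annihilates $F'/K_i$. So (N1) gives:

> **(N2)** If $K_i\ne F'$, the values at $o$ of the elements of $K_i$ lie in a line in $\mathbb Ce\oplus\mathbb Ce'$.

### 4.2. Translates of the distraction

Put $\ell_i=y_0-i\varepsilon y_d$. Define a degree-preserving $A'$-linear automorphism $D_\varepsilon$ of $F$ by
$$D_\varepsilon(y_0^iv)=\ell_0\cdots\ell_{i-1}v\qquad(v\in F').$$
Since $y_0=\ell_i+i\varepsilon y_d$ and $K_i\subset K_{i+1}$, the image $D_\varepsilon K$ is an $A$-submodule. This is the distraction of $K$.

In (I), let $\theta_\varepsilon:N\to D_\varepsilon N$ be the $A$-linear isomorphism with $e\mapsto e$ and $e_+\mapsto\ell_0\cdots\ell_{w-1}e'$. In (II), $D_\varepsilon N=N$, and we put $\theta_\varepsilon=1$.

For $p\in\mathbb C^{d-1}$, let $\tau_p$ act on $F$ by $y_i\mapsto y_i+p_iy_0$ for $1\le i\le d-1$, fixing $y_0,y_d,e,e'$. It preserves $N$ and commutes with $u_c$. The submodules
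$$K(\varepsilon,p)=\tau_p^{-1}\theta_\varepsilon^{-1}D_\varepsilon K\subset N$$
all have the same Hilbert function. They form a flat family with $K(0,0)=K$.

**Lemma 4.1.** *Fix $m\gg0$. There is a holomorphic germ $c=c(\varepsilon,p)$, vanishing at the origin and identically zero if $w=0$, such that*
$$(K_0)_m\subset u_cK(\varepsilon,p)$$
*for all small $(\varepsilon,p)$.*

*Proof.* Let $X$ be the Quot scheme of subsheaves of $\widetilde N$ on $\Pi_j$ with the Hilbert polynomial of $K$. Embed $X$ in a Grassmannian of subspaces of $N_m$. Choose a $\lambda$-invariant complement $V$ to $K_m$ in $N_m$. Taking graphs identifies an invariant open neighbourhood $X^\circ$ of $K$ in $X$ with a closed subscheme of $\operatorname{Hom}(K_m,V)$. The point $K$ corresponds to $0$.

Write $\varphi=\varphi_++\varphi_{\le0}$ according to $\lambda$-weights. Call $\varphi$ *positive* if $\varphi=\varphi_+$. Equivalently, $\lambda(s)\varphi\to0$ as $s\to0$.

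*Step 1: the positive points of $X^\circ$ are exactly the $u_cK$.* These points are positive because $\lambda(s)u_cK=u_{s^wc}K$.

Conversely, a positive point gives a subsheaf $E'\subset R$ containing $I_{\Pi_j}R$, with $\lambda(s)E'\to E$. By openness, $E'$ is stable. Its class is fixed by $\lambda_0,\dots,\lambda_{j-1}$, since these act trivially on $\Pi_j$. Lemma 2.2(2) gives $E'\cong E$. Both sheaves have reflexive hull $R$, so $E'=gE$ for some $g\in\operatorname{Aut}(R)$.

Since $E$ is simple, the orbit map embeds $\operatorname{Aut}(R)/\mathbb G_m$ as a locally closed subvariety of $X$. Thus $\lambda(s)g\lambda(s)^{-1}\to1$ in this group, which is $PGL_2$ in (I) and $\{u_c\}$ in (II). In either case $g$ is a scalar multiple of some $u_c$.

*Step 2: a slice.* If $w>0$, the point $u_cK$ has coordinates $c\varphi_1+c^2\varphi_2+\cdots$, where $\varphi_i$ has weight $iw$. We have $\varphi_1\ne0$, because the orbit map is an embedding. Choose a linear form $\eta$ on $\operatorname{Hom}(K_m,V)$ that depends only on the weight $w$ component and satisfies $\eta(\varphi_1)=1$. Then $\eta(u_cK)=c$. If $w=0$, put $\eta=0$.

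The set $Y=X^\circ\cap\{\eta=0\}$ is closed and $\lambda$-invariant. By Step 1 it contains no nonzero positive point.

*Step 3: $\varphi_+=0$ for all $\varphi\in Y$ near $0$.* Otherwise there is a sequence $\varphi^{l}\to0$ in $Y$ with $\varphi^l_+\ne0$. Use a Hermitian norm for which the weight spaces are orthogonal. For large $l$, choose a real $s_l\ge1$ with $\|\lambda(s_l)\varphi^l_+\|=1$. Then
$$\|\lambda(s_l)\varphi^l_{\le0}\|\le\|\varphi^l\|\to0 .$$
So a subsequence of $\lambda(s_l)\varphi^l$ converges to a nonzero positive point of $Y$, a contradiction.

*Step 4.* If $w>0$, the implicit function theorem gives a germ $c(\varepsilon,p)$ with $u_cK(\varepsilon,p)\in Y$. If $w=0$, take $c=0$. By Step 3, $u_cK(\varepsilon,p)_m$ is the graph of a map that does not raise weights. That map sends $(K_0)_m$ into $F'$. Hence
$$\dim\big(u_cK(\varepsilon,p)_m\cap F'\big)\ge\dim(K_0)_m .$$
All of $D_\varepsilon,\theta_\varepsilon,\tau_p,u_c$ are the identity modulo $y_0F$. So the intersection on the left is contained in $(K_0)_m$, and the two spaces are equal. ∎

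Let $v=ae+be'\in(K_0)_m$. The lemma says that $\theta_\varepsilon u_{-c}\tau_pv\in D_\varepsilon K$. In (I) with $w>0$ we have $b=0$. In all other cases $w\le1$ and $\theta_\varepsilon=1$. So in every case
$$\tau_p(a)\,(e-c\,\ell_0\cdots\ell_{w-1}e')+\tau_p(b)\,e'\in D_\varepsilon K.$$
The substitution $y_0=i\varepsilon y_d$ kills $\ell_i$, so it maps $D_\varepsilon K$ into $K_i$. Therefore, for $i\ge1$,
$$a^{(i)}\Big(e-c\,i(i-1)\cdots(i-w+1)\,\varepsilon^wy_d^w\,e'\Big)+b^{(i)}e'\in K_i .\tag{2}$$
Here
$$a^{(i)}=a(y_1+i\varepsilon p_1y_d,\ \dots,\ y_{d-1}+i\varepsilon p_{d-1}y_d,\ y_d),$$
and similarly for $b$. The value of $a^{(i)}$ at $o$ is $a(i\varepsilon p,1)$.

### 4.3. The main step

**Proposition 4.2.** *If $K_0\ne0$, then $w=0$ and $y_0F\subset K$.*

*Proof.* We take $m$ so large that $(K_0)_m$ generates $K_0$ in degrees at least $m$.

*Case 1: $w=0$.* Here $E\subset\mathcal O^2$, and $Q=\mathcal O^2/E$ is the sheaf of $F/K$.

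Suppose that $(K_0)_m\subset A'v$ for a constant vector $v$. Then $K_0$ has rank one, so $Q$ has dimension $d-1$. But $Q_v$ is killed by a power of $y_0$ and by a nonzero element of $A'$, so it has smaller dimension. This contradicts Lemma 2.1.

By Zariski density, the values of the elements of $(K_0)_m$ at the points $(\varepsilon p,1)$, for small $(\varepsilon,p)$, therefore span $\mathbb C^2$. By (2), these are values at $o$ of elements of $K_1$. Now (N2) gives $K_1=F'$, as required.

*Case 2: situation (I) with $w>0$.* We derive a contradiction. Take $0\ne ae\in(K_0)_m$. Choose a small $(\varepsilon,p)$ with $\varepsilon\ne0$ and $a(\varepsilon p,1)\,a(2\varepsilon p,1)\ne0$. By (N1), we may cancel $a^{(i)}$ in (2) for $i=1,2$.

If $w\ge2$ or $c=0$, we get $e\in K_1$. Since $K_0\subset A'e$, every $K_i$ is then the direct sum of its intersections with $A'e$ and $A'e'$. So $E$ decomposes, contrary to stability.

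Otherwise $w=1$ and $\kappa=c\varepsilon\ne0$, and
$$e-\kappa y_de'\in K_1,\qquad e-2\kappa y_de'\in K_2 .$$
By (N2), $K_2=F'$. So $N/K=Q^0\oplus Q^1$ has only the $\lambda$-weights $0$ and $1$. The submodule $Q^+$ generated by $e_+=y_0e'$ lies in $Q^1$. Since $\kappa y_de_+\equiv y_0e$ modulo $K$, we have $y_dQ^+\subset y_0Q^0$. Multiplication by $y_d$ is injective by (N1). So in every degree $t$,
$$\dim Q^+_t\le\min(\dim Q^0_t,\ \dim Q^1_t).$$
Thus $2P_{Q_{e_+}}\le P_Q$, contradicting Lemma 2.1.

*Case 3: $R=R_2$.* We again derive a contradiction. Here $w=1$ and $d=n\ge3$. Take $0\neq f\cdot(y_1e+y_2^2e')\in(K_0)_m$.

Suppose that $K_1\ne F'$. By (N2) and (2), there is a fixed pair $(\alpha,\beta)\ne(0,0)$ such that
$$f(\varepsilon p,1)\,\big[\varepsilon p_1(\alpha-c\varepsilon\beta)+\varepsilon^2p_2^2\beta\big]=0$$
for all small $(\varepsilon,p)$. Holomorphic germs form a domain, so
$$p_1(\alpha-c\varepsilon\beta)+\varepsilon p_2^2\beta=0 .$$
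Setting $p_1=0$ gives $\beta=0$, and then $\alpha=0$, which is impossible.

So $K_1=F'$, and $y_0e'$ is a nonzero global section of $E$. But (1) gives $P_E\le P_{R_2}<2P_{\mathcal O}$. Thus $\mathcal O\subset E$ destabilizes $E$. ∎

If $R/E$ has codimension at least two in $\Pi_j$, it is killed by a power of $y_1$, and so $K_0\ne0$. This always holds in situation (II). In particular, **$R$ is not $R_2$**.

## 5. Reduction to standard forms

A stable extremal sheaf is therefore a subsheaf of $\mathcal O^2$. A strictly semistable point has $c_1=0$ and is represented by $I_{Z_1}\oplus I_{Z_2}$, where $Z_1$ and $Z_2$ have the same Hilbert polynomial.

So every equivalence class contains a subsheaf of $\mathcal O^2$, with quotient of Hilbert polynomial $q$. If $q=0$, every class contains $[\mathcal O^2]$, and there is nothing more to prove. From now on assume that $M\ne\emptyset$ and
$$q(t)=r\,t^k/k!+\text{lower terms},\qquad r\ge1 .$$
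Either $k\le n-2$ and $c_1=0$, or $(k,r)=(n-1,1)$ and $c_1=-1$.

Put $\Pi=\Pi_{n-k-1}\cong\mathbb P^{k+1}$, with coordinates $y_0,\dots,y_{k+1}$, and let $\Lambda=\{y_0=0\}\subset\Pi$. For $\mathcal K\subset\mathcal O_\Pi^2$, write $\widehat{\mathcal K}$ for its preimage in $\mathcal O_{\mathbb P^n}^2$.

**Proposition 5.1.** *Every equivalence class in $M$ contains a semistable sheaf $\widehat{\mathcal K}$ with $\mathcal K\subset\mathcal O^2_\Pi$. If $k\ge1$, we may also arrange the following.*

- *(a) If $r=1$, then $\mathcal O^2_\Pi/\mathcal K$ is the cokernel of $I_{Z/\Lambda}(-1)\xrightarrow{(y_1,y_2)}\mathcal O_\Lambda^2$, for a closed subscheme $Z\subsetneq\Lambda$.*
- *(b) If $r\ge2$, then $\mathcal K$ is isomorphic to a subsheaf of $\mathcal O_\Pi(-1)^2$.*

*Proof.* Take an extremal point of the class. Suppose first that it is $[I_{Z_1}\oplus I_{Z_2}]$. By Hartshorne's theorem we may move both $Z_i$ to the lexicographic subscheme with their Hilbert polynomial. This subscheme lies in $\Pi$ and contains $\Lambda$. Then $\mathcal K\subset y_0\mathcal O_\Pi^2$ and $r\geq 2$, as required.

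Now let the extremal point be a stable sheaf $E$. If $R=R_1$, Proposition 4.2 gives (a).

If $R=\mathcal O^2$, apply Proposition 4.2 successively for $j=0,\dots,n-k-2$. At each step $Q=\mathcal O^2/E$ has codimension at least two in $\Pi_j$, so we conclude that $x_jQ=0$. Hence $Q$ is an $\mathcal O_\Pi$-module. This finishes the case $k=0$.

For $k\ge1$, use the set-up of Section 4 once more, with $j=n-k-1$. There are three cases.

*Case $K_0\ne0$.* By Proposition 4.2, $w=0$ and $Q$ is the sheaf of $F'/K_0$ on $\Lambda$. Since $\dim Q=k$, the module $K_0$ has rank one, and $r=1$. So $K_0$ is an ideal times $fe+ge'$, where $f,g$ are coprime forms of the same degree $\delta$. Lemma 2.1 excludes $\delta=0$.

The action of $G$ shows that the pencil $\langle f,g\rangle$ on $\Lambda$ is $B$-invariant. It is therefore $y_1^{\delta-1}\langle y_1,y_2\rangle$. Coprimality gives $\delta=1$, and a change of basis gives (a).

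*Case $K_0=0$ and $w=0$.* Then $K\subset y_0A^2\cong A(-1)^2$.

*Case $K_0=0$ and $w>0$.* The action of $G$ on $H^0(R)$ gives a homomorphism $B\to PGL_2$, which maps $\lambda$ onto a maximal torus. For $l\ge2$, the unipotent substitutions $y_l\mapsto y_l+ty_1$ commute with $\lambda$. Their images lie in that torus, so they are trivial. Hence $K\subset N=A^2$ is closed under the operators $y_1\,\partial/\partial y_l$ for $l\ge2$.

It follows that
$$\overline K=\{v\in N: y_1^av\in K\text{ for some }a\}$$
is closed under $\partial/\partial y_l$ for $l\ge2$. By Taylor's formula, $\overline K$ is extended from a graded submodule $K^\flat\subset\mathbb C[y_0,y_1]^2$. Since $y_1$ is a nonzerodivisor on the quotient by $K^\flat$, the Auslander–Buchsbaum formula shows that $K^\flat$ is free. So $\overline K\cong A(-a)\oplus A(-b)$.

If $\overline K$ contained a nonzero constant vector $v$, then $Q_v$ would have dimension less than $k$, contradicting Lemma 2.1. Thus $a,b\ge1$, and $K$ embeds in $A(-1)^2$.

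In the last two cases $r=-c_1(\mathcal K)\ge2$, and (b) holds. ∎

## 6. Connecting the standard forms

The next lemma allows us to move $\mathcal K$ freely in case (b).

**Lemma 6.1.** *Let $1\le k\le n-2$, and let $\mathcal K\subset\mathcal O_\Pi(-1)^2$ be any subsheaf of rank two. For a general matrix of linear forms $\alpha:\mathcal O_\Pi(-1)^2\to\mathcal O_\Pi^2$, the sheaf $\widehat{\alpha\mathcal K}$ is stable.*

*Proof.* Write $\mathcal K=f\mathcal K'$, where $\mathcal K'\subset\mathcal O_\Pi(-1-\delta)^2$ and the form $f$ has the largest possible degree $\delta$. The sheaf $Q=\mathcal O^2_\Pi/\alpha\mathcal K$ has dimension $k$ and multiplicity $r\ge2\delta+2$.

Call a row $(a_1,a_2)$ of linear forms *bad* if the induced map $\mathcal K'\to\mathcal O_\Pi(-\delta)$ vanishes along some prime divisor $D$. We claim that the bad rows lie in a closed cone of codimension at least two.

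If $D$ is not in the support of $\mathcal O_\Pi(-1-\delta)^2/\mathcal K'$, then both $a_i$ vanish on $D$. They are then linearly dependent, which is a condition of codimension $k+1\ge2$.

For each of the finitely many other $D$, maximality of $\delta$ gives a section $(v_1,v_2)$ of a twist of $\mathcal K'$ that does not vanish along $D$. The linear map
$$(a_1,a_2)\mapsto(a_1v_1+a_2v_2)|_D$$
has rank at least two, because $D$ is integral and spans at least a line. This proves the claim.

The nonzero combinations of the rows of $\alpha$ form a general line in the projective space of rows, so none of them is bad. Let $v\ne0$, and let $\xi$ be a nonzero functional on $\mathbb C^2$ that kills $v$. Then $Q/Q_v$ is the cokernel of $\xi\alpha:\mathcal K\to\mathcal O_\Pi$, which has multiplicity $\delta$ in dimension $k$. So $Q_v$ has multiplicity $r-\delta>r/2$, and Lemma 2.1 applies. ∎

The last lemma is a special case of Pardue's theorem [Pa]. We include a short proof.

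**Lemma 6.2.** *In a Quot scheme of rank two subsheaves of $\mathcal O_\Pi^2$ with fixed Hilbert polynomial, every point is equivalent to some $\mathcal O_\Pi\oplus I_Z$ with $Z\subsetneq \Pi$. Any two points are equivalent.*

*Proof.* Under a diagonal one-parameter subgroup of $GL_2$, each point specializes to a sum of ideal sheaves $I_1e\oplus I_2e'$. Only finitely many polynomials $P_{I_1}$ occur, since the fixed locus is of finite type. In a given class, choose such a sum with $P_{I_1}$ maximal.

For any projective transformation $g$ of $\Pi$, the subsheaf $I_1e\oplus(gI_2)(e+e')$ lies in the same class. It specializes to
$$(I_1+gI_2)\,e\oplus(I_1\cap gI_2)\,e'.$$
By maximality, $gI_2\subset I_1$ for all $g$. Since $I_2\ne0$, this forces $I_1=\mathcal O_\Pi$. Hartshorne's theorem, applied to $I_2$, gives the second assertion. ∎

### Proof of Theorems A and B

The integers $k$ and $r$ depend only on $P$. For Theorem A, it suffices to show that the sheaves given by Proposition 5.1 are all equivalent. In each case we also determine the possible $q$, which gives Theorem B.

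**The case $k=0$.** Here $\Pi=\mathbb P^1$. The Quot scheme of colength $r$ subsheaves of $\mathcal O_{\mathbb P^1}^2$ is a smooth, irreducible, rational projective variety [St]. Any two of its points lie on a single rational curve [Ko, IV.3.9]. By (F), all semistable $\widehat{\mathcal K}$ are equivalent.

Lemma 2.1 excludes $r=1$. For $r\ge2$, take quotients of length one at $r$ distinct points, with distinct kernels in $\mathbb C^2$. Every $Q_v$ has length at least $r-1\ge r/2$, so the kernel is semistable. This gives (2) of Theorem B for $k=0$.

**The case $k\ge1$, $r=1$.** For any $Z\subsetneq\Lambda$, consider the quotient $Q$ in Proposition 5.1(a). Every $Q_v$ has dimension $k$ and multiplicity one, so the kernel of $\mathcal O^2\to Q$ is stable. The Hilbert polynomial of $Q$ is the one in (1) of Theorem B.

Thus $q$ determines the Hilbert polynomial of $Z$. These stable sheaves form a flat family over the corresponding Hilbert scheme of $\Lambda$. By Hartshorne's theorem they are all equivalent.

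**The case $k\ge1$, $r\ge2$.** Let $X$ be the Quot scheme of subsheaves $\mathcal K\subset\mathcal O_\Pi(-1)^2$ with $P_{\mathcal K}=2P_{\mathcal O_\Pi}-q$.

Fix $\mathcal K\in X$. The injective maps $\varphi$ form an open subset of the vector space $\operatorname{Hom}(\mathcal K,\mathcal O^2_\Pi)$, and over it the sheaves $\widehat{\varphi\mathcal K}$ form a flat family. By Lemma 6.1 this family has semistable members. By (F), they all lie in one class $\mathcal C(\mathcal K)\subset M$. By Proposition 5.1(b), every class in $M$ has this form.

Suppose that $\mathcal K_1$ and $\mathcal K_2$ lie on a rational curve in $X$. Choose $\alpha$ that is general for both in the sense of Lemma 6.1. Applying $\alpha$ along the curve gives a flat family whose members at $\mathcal K_1$ and $\mathcal K_2$ are stable. By (F), $\mathcal C(\mathcal K_1)=\mathcal C(\mathcal K_2)$. Lemma 6.2, twisted by $\mathcal O(-1)$, now shows that $M$ has only one class.

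Lemma 6.2 also shows that $X$ contains $\mathcal O_\Pi(-1)\oplus I_Z(-1)$ for some $Z\subsetneq\Pi$. So $q$ has the form (2) of Theorem B. Conversely, Lemma 6.1 produces a stable sheaf from every such $Z$. ∎

## References

[ABJR] C. Almeida, N. Bignami, M. Jardim, A. T. Ricolfi, *Moduli spaces of rank 2 sheaves on $\mathbb P^3$ via Quot schemes*, arXiv:2611.01961.

[AJO] C. Almeida, M. Jardim, L. Oliveira, *The moduli space of torsion-free sheaves with quasi-maximal third Chern class*, arXiv:2609.32668.

[AJT] C. Almeida, M. Jardim, A. S. Tikhomirov, *Irreducible components of the moduli space of rank 2 sheaves of odd determinant on the projective space*, arXiv:1903.00292.

[Ba] E. Baldwin, *A GIT construction of moduli spaces of stable maps in positive characteristic*, arXiv preprint, July 2007.

[GJ] D. Guimarães, M. Jardim, *Moduli spaces of quasi-trivial sheaves*, arXiv:2108.01506.

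[GK] A. Gholampour, M. Kool, *Stable reflexive sheaves and localization*, arXiv:1308.3688.

[H1] R. Hartshorne, *Connectedness of the Hilbert scheme*, Publ. Math. IHÉS 29 (1966).

[H2] R. Hartshorne, *Stable reflexive sheaves*, Math. Ann. 254 (1980).

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge University Press, 2010.

[JMT] M. Jardim, D. Markushevich, A. S. Tikhomirov, *Two infinite series of moduli spaces of rank 2 sheaves on $\mathbb P^3$*, arXiv:1604.01605.

[Ko] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[KP] B. Kim, R. Pandharipande, *The connectedness of the moduli space of maps to homogeneous spaces*, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

[OS] C. Okonek, H. Spindler, *Das Spektrum torsionsfreier Garben II*, in Lecture Notes in Math. 1165, Springer, 1985.

[Pa] K. Pardue, *Deformation classes of graded modules and maximal Betti numbers*, Illinois J. Math. 40 (1996).

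[Sch] B. Schmidt, *Rank two sheaves with maximal third Chern character in three-dimensional projective space*, arXiv:1811.11951.

[St] S. A. Strømme, *On parametrized rational curves in Grassmann varieties*, in Lecture Notes in Math. 1266, Springer, 1987.

[TV] A. S. Tikhomirov, D. A. Vassiliev, *Moduli of rank two semistable sheaves on rational Fano threefolds of the main series*, arXiv:2405.20460.
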